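\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Degenerate behavior in real-analytic dynamics:\\
circles of periodic points and generic fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\An{\mathbb{A}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We consider real-analytic diffeomorphisms of a closed manifold of dimension at least three. We describe a non-empty $C^2$-open set of maps which have a robust heterodimensional cycle with two saddle-foci. Near every analytic map from this set, in a Baire space of maps holomorphic in a fixed thin complex neighborhood of the manifold, diffeomorphisms with a whole circle of periodic points are dense. It follows that, for a locally generic real-analytic diffeomorphism, the number of hyperbolic periodic points grows faster than any prescribed sequence along a subsequence of periods. This settles the analytic case of a question of Smale, Bowen and Arnold in every dimension greater than two.
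\end{abstract}

{\footnotesize 2020 \emph{Mathematics Subject Classification}: 37C35; 37C20, 37C29, 37G25, 32W05.}

\section{Introduction}

Non-hyperbolic smooth systems can be extremely complicated. It is natural to ask how much of this complexity is due to the dynamics, and how much to the flexibility of smooth functions. The number of periodic points is a classical test. For algebraic maps, isolated periodic points multiply at most exponentially, and Artin and Mazur \cite{AM} deduced the same bound for a dense set of smooth maps. Smale, Bowen and Arnold asked what happens for a generic map; see \cite[Problem 1989-2]{Ar} and the account in \cite{Be}.

In the smooth category there is no generic bound at all. Kaloshin \cite{Ka} proved this in the Newhouse domain, using the degenerate bifurcations found by Gonchenko, Shilnikov and Turaev \cite{GST}. For systems with heterodimensional cycles it was proved by Bonatti, D\'iaz and Fisher \cite{BDF} in the $C^1$-topology. Higher regularity was treated by Asaoka, Shinohara and Turaev, first for semigroup actions on the interval \cite{AST1} and then for diffeomorphisms \cite{AST2}. Berger \cite{Be} completed the answer for $2\le r\le\infty$ in all dimensions.

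These proofs do not apply to analytic maps. The question whether super-exponential growth can be generic in the analytic category was raised in \cite{AST1}. For diffeomorphisms, it is the parameter-free analytic case of the main conjecture in the introduction of \cite{Be}. The closest earlier result is due to Asaoka \cite{As}. Using KAM circles, he proved that fast growth is dense in an open set of analytic Hamiltonian diffeomorphisms of the two-torus. He works with the direct limit topology, which lacks the Baire property, and his complex neighborhood shrinks at every step. The problem without area preservation is recorded as open in \cite{AST2}. Our result is the following.

\medskip
{\bf Main Result}: {\it On every closed real-analytic manifold of dimension at least three there is a non-empty $C^2$-open set $\cW$ of diffeomorphisms with the following property. Near each analytic map in $\cW$, among analytic maps of any fixed sufficiently small complex width, circles of periodic points occur densely (Theorem~\ref{thm:circles}) and arbitrarily fast growth of the number of periodic points is generic (Theorem~\ref{thm:growth}).}
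\medskip

Let us explain where the difficulty lies. Degeneracies of any finite order, and even universal dynamics, can be created by analytic perturbations \cite{GTS,MT}. However, the period is then chosen after the order of the degeneracy, and nothing follows about the growth rate. To beat an arbitrary sequence we want to choose the period first. This leads to a curve of periodic points, which is a condition of infinite codimension, and it has to be met exactly without cut-off functions. There are also real obstructions. A holomorphic H\'enon-like map of degree two in a bidisc has at most $2^n$ points of period $n$ \cite{Du}. So do all nearby holomorphic maps, even when they lie in the Newhouse domain.

We now describe the scheme of the proof. A map in $\cW$ has saddle-foci $P$ and $Q$ such that $W^u(P)$ and $W^s(Q)$ meet along a circle $\Gamma$. A blender \cite{BD} allows us to connect $Q$ back to $P$. We look for a circle of periodic points which starts near $\Gamma$, makes many turns along the cycle away from $\Gamma$, and comes back.

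First, we study the limit in which the times spent near $P$ and $Q$ tend to infinity. After a rescaling, one turn can then realize any real affine map, and also the relation $\xi^2+\xi'^2=1$. These two operations suffice to approximate any analytic circle diffeomorphism. Hence the transition along $\Gamma$ can be cancelled with arbitrary precision. It is essential that this uses a fixed finite number of conditions on the map, whatever the precision is.

Second, we remove the remaining error. The complexification of $\Gamma$ leaves the complex neighborhood in which perturbations are measured, while all its other iterates stay well inside. We can therefore extend the error from this curve to a global holomorphic perturbation, and make it negligible near the rest of the orbit. A fixed point theorem then gives an exact solution. We do this twice: once for the limit relations, and once, with the number of turns already fixed, for true orbits.

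The idea of cancelling a transition map by repeated passages along a cycle comes from \cite{GTS,AST1}. Limit relations near a cycle of two saddle-foci, under the arithmetic condition which we use, were studied by Li and Turaev \cite{LT}. Our use of flows follows Anders\'en--Lempert theory \cite{AL,FR}. The extension is done by H\"ormander's estimate \cite{Ho} with a singular weight, as in \cite{Bo}.

We do not treat surface diffeomorphisms, the interval semigroups of \cite{AST1}, or the part of Berger's conjecture which concerns families.

\section{Main results}\label{sec:main}

\subsection{Spaces of analytic diffeomorphisms and the open set $\cW$}

Let $M$ be a closed real-analytic manifold of dimension $d\ge3$, analytically embedded in $\RR^N$. Let $M^\CC\subset\CC^N$ be a small complexification of $M$, and let $\pi$ be the holomorphic retraction onto $M^\CC$ which extends the nearest point projection. For small $\delta>0$, put
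\[
M_\delta=\{\zeta\in M^\CC\mid|\im\zeta|<\delta\}.
\]
A holomorphic map is called {\it real} if it commutes with complex conjugation. Let $\cO_\delta$ be the space of real holomorphic maps from a neighborhood of $\overline{M_\delta}$ to $\CC^N$, with the norm
\[
\|u\|_\delta=\sup_{M_\delta}|u|+\mathrm{Lip}(u|_{M_\delta}).
\]
Elements of its completion are holomorphic in $M_\delta$ and $C^1$ up to the boundary. We denote by $\Diff_\delta(M)$ the set of those which restrict to a diffeomorphism of $M$. It is an open subset of a closed subset of a Banach space, so it is a Baire space. We write perturbations as
\[
f\oplus u=\pi\circ(f+u).
\]
If $f_0$ is an analytic diffeomorphism and $\delta$ is small, then diffeomorphisms from $\cO_\delta$ are dense in a neighborhood of $f_0$ in $\Diff_\delta(M)$: it suffices to compose approximating maps with $\pi$.

Let $\cW$ be the set of $f\in\Diff^2(M)$ which satisfy the following four conditions.
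\begin{description}
\item[Saddle-foci] The map $f$ has fixed points $P$ and $Q$ with simple multipliers, all real except for one conjugate pair at each point. At $P$, the pair $\mu,\bar\mu$ lies outside the unit circle and the other multipliers lie inside. At $Q$, the pair $\lambda,\bar\lambda$ lies inside the unit circle, one multiplier $\gamma$ lies outside, and the remaining $d-3$ have modulus less than $|\lambda|$.
\end{description}
We identify the two eigenplanes with $\RR^2$ so that $Df$ acts on them by similarities, again denoted by $\mu$ and $\lambda$. In a chart centered at $Q$, let $\Pi$ be the spectral projection to the eigenplane. The {\it central linearization} $\psi^s:W^s(Q)\to\RR^2$ is
\begin{equation}\label{eq:psi}
\psi^s=\lim_{n\to\infty}\lambda^{-n}\circ\Pi\circ f^n .
\end{equation}
We define $\psi^u:W^u(P)\to\RR^2$ in the same way, using $f^{-1}$. Both maps are $C^2$ (see Section~\ref{sec:example}).
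\begin{description}
\item[Heteroclinic circle] The manifolds $W^u(P)$ and $W^s(Q)$ meet transversally along a circle $\Gamma$. For all $j\ne0$ we have $f^j(\Gamma)\cap\Gamma=\emptyset$, and $\|Df^jv\|<1/4$ for every unit vector $v$ tangent to $\Gamma$. There are linear forms $\ell,\ell'$ such that each of the functions $\ell\circ\psi^s$ and $\ell'\circ\psi^u$ has exactly two critical points on $\Gamma$, both non-degenerate.
\end{description}
For a plane curve $z(\tau)$ with $z(0)$ and $z'(0)$ linearly independent, define the number $\alpha(z)$ by $z''(0)\in\alpha(z)z(0)+\RR z'(0)$. Its sign tells whether the curve bends away from the origin or towards it. The sign is invariant under reparametrizations and linear isomorphisms.
\begin{description}
\item[Sign condition] There is a point $p$ of transverse intersection of $W^u(P)$ and $W^s(Q)$, outside the orbit of $\Gamma$, with the following property. If $w(\tau)$ and $z(\tau)$ are the images under $\psi^u$ and $\psi^s$ of the heteroclinic arc centered at $p$, then $\alpha(w)$ and $\alpha(z)$ are defined and $\alpha(w)\alpha(z)<0$.
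\item[Blender] The point $Q$ belongs to a hyperbolic basic set $\Lambda$. There is a compact set $K_0$, disjoint from $\Gamma$, such that $\Lambda\cup\{P\}\subset\Int K_0$ and, for every $g$ which is $C^1$-close to $f$, the set $W^u(\Lambda_g)\cap W^s(P_g)$ contains an orbit lying in $\Int K_0$.
\end{description}

\begin{prop}\label{prop:W}
The set $\cW$ is non-empty and open in $\Diff^2(M)$. In particular, it contains analytic maps.
\end{prop}

\subsection{Fast growth and circles of periodic points}

Let $\Per_h(f,n)$ be the set of hyperbolic periodic points of least period $n$.

\begin{thm}\label{thm:growth}
Let $f_0\in\cW$ be real-analytic. For every sufficiently small $\delta>0$ there is an open neighborhood $\cU$ of $f_0$ in $\Diff_\delta(M)$ such that, for any sequence $(a_n)$ of positive integers, a generic $f\in\cU$ satisfies
\begin{equation}\label{eq:fast}
\limsup_{n\to\infty}\frac{\#\Per_h(f,n)}{a_n}=\infty .
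\end{equation}
\end{thm}

We derive it from the following density result, which holds in the same $\cU$.

\begin{thm}\label{thm:circles}
For every $n_0$, a dense set of maps in $\cU$ have an embedded analytic circle all of whose points are periodic, with the same least period $n\ge n_0$.
\end{thm}

Let $\Diff^\omega(M)$ carry the direct limit topology, as in \cite{As}. The inclusion of $\Diff_\delta(M)$ into it is continuous, so Theorem~\ref{thm:growth} gives the following.

\begin{cor}
For any sequence $(a_n)$, the maps satisfying \eqref{eq:fast} are dense in the non-empty open subset $\cW\cap\Diff^\omega(M)$ of $\Diff^\omega(M)$.
\end{cor}

\subsection{Organization of the paper}

Section~\ref{sec:cancel} contains the approximation result for circle maps, which involves no dynamics on $M$. In Section~\ref{sec:connect} we create a cycle and describe the orbits which pass along it. Section~\ref{sec:closing} gives the closing lemma for complex curves. In Section~\ref{sec:creation} we combine these tools and prove both theorems. Proposition~\ref{prop:W} is proved in Section~\ref{sec:example}.

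\section{Cancellation of circle diffeomorphisms}\label{sec:cancel}

Put $\TT=\RR/2\pi\ZZ$. By an {\it annulus} we mean a set
\[
\An=\{s\in\CC/2\pi\ZZ\mid|\im s|\le b(\re s)\},
\]
where $b$ is positive and continuous. Let $\cH=\cH(\An)$ be the real Banach space of functions which are continuous on $\An$, holomorphic in its interior and real on $\TT$, with the supremum norm.

A real holomorphic function $\theta$ on the lift of a neighborhood of $\An$ is {\it monotone} if $\theta(s+2\pi)=\theta(s)+2\pi$ and
\[
\re\frac{\theta(s)-\theta(s')}{s-s'}>0\qquad(s\ne s').
\]
It then induces an injective map to $\CC/2\pi\ZZ$ which sends $\TT$ onto $\TT$.

We consider three kinds of {\it steps} from a function $\xi\in\cH$ to a function $\tilde\xi\in\cH$:
\begin{itemize}
\item an {\it affine step}: $\tilde\xi=a\xi+b$, with $a,b\in\RR$ and $a\ne0$;
\item a {\it regular step}: $\xi^2+\tilde\xi^2=1$, and $\tilde\xi$ has no zero in $\An$;
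\item a {\it fold step}: $\xi^2+\tilde\xi^2=1$, and $\tilde\xi$ has exactly two zeros in $\An$. They are real and simple, and $\xi$ equals $1$ at one of them and $-1$ at the other.
\end{itemize}

\begin{prop}\label{prop:cancel}
Let $\theta_0$ and $\theta_1$ be monotone near $\An$. For any $\eps>0$, a finite sequence of steps leads from $\cos\theta_0$ to a function which is $\eps$-close to $\cos\theta_1$ in $\cH$.
\end{prop}

We use the following terminology. Let $\cS$ be a family of holomorphic maps between open subsets of $\CC$, or of $\CC/2\pi\ZZ$, which is closed under composition. A map is a {\it limit} of $\cS$ if it is a uniform limit of members of $\cS$ on every compact subset of its domain. Compositions and locally uniform limits of limits are limits. A holomorphic vector field on an open set $O$ is {\it available} if its time-$t$ map is a limit of $\cS$ for every real $t$. Here the time-$t$ map is defined at the points whose trajectories stay in $O$ up to time $t$. By the product formulas for the flows of a sum and of a bracket, the available fields on $O$ form a real Lie algebra. It is closed under locally uniform convergence.

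\begin{proof}
Let $J(\xi)=\sqrt{1-\xi^2}$, regarded as a real involution of a small neighborhood $D$ of $1/\sqrt2$. Let $\cS_1$ consist of the compositions of $J$ and invertible real affine maps. Applying a member of $\cS_1$ to a function amounts to a sequence of affine and regular steps.

First, we show that every real polynomial field on $\CC$ is available for $\cS_1$. The map $J$ conjugates the field $\xi$ to $\xi-1/\xi$, so $1/\xi$ is available on $D$. By affine conjugation, $1/(1+\eta\xi)$ is available on any given disc for all small real $\eta$. Differentiating in $\eta$ at $0$, we obtain all the fields $\xi^k$.

Next, we pass to the cylinder. A {\it move} is a real injective holomorphic map $\Theta$, defined on a neighborhood of $\TT$ and mapping $\TT$ onto itself, such that
\[
\cos\circ\,\Theta=S\circ\cos\quad\text{or}\quad\sin\circ\,\Theta=S\circ\sin
\qquad\text{for some }S\in\cS_1.
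\]
Let $\cS_2$ consist of the compositions of moves. For a real polynomial $h$, let $\Phi$ and $\Theta$ be the time-$t$ maps of the fields $(1-\xi^2)h(\xi)$ and $-\sin\theta\cdot h(\cos\theta)$. Then $\cos\circ\,\Theta=\Phi\circ\cos$. Let $K\supset\TT$ be a compact subset of the domain of $\Theta$, symmetric under conjugation. Take $S_k\in\cS_1$ converging to $\Phi$ near $\cos K$. After composing them with affine maps which tend to the identity, we have $S_k(\pm1)=\pm1$. Since $\Phi$ is injective and fixes $\pm1$, the functions
\[
\rho_k=\frac{1-S_k^2}{1-\Phi^2}
\]
are holomorphic near $\cos K$ and converge to $1$. The formulas
\[
\cos\Theta_k(\theta)=S_k(\cos\theta),\qquad
\sin\Theta_k(\theta)=\sin\Theta(\theta)\cdot\sqrt{\rho_k(\cos\theta)}
\]
define real holomorphic maps $\Theta_k$ converging to $\Theta$ near $K$. For large $k$ they are injective near $K$, so they are moves. Thus the fields $\sin k\theta$ are available for $\cS_2$. Exchanging the roles of sine and cosine, we see that $\cos\theta$ is available too. Since $[\cos\theta,\sin\theta]=1$ and $[1,\sin k\theta]=k\cos k\theta$, all real trigonometric polynomials are available.

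Now let $O$ be the interior of a slightly larger annulus, and put $\theta_t=(1-t)\theta_0+t\theta_1$. These functions are monotone, so $\theta_t(O)$ is a doubly connected domain containing $\TT$. By Runge's theorem in the variable $e^{i\theta}$, the field $Y_t=(\theta_1-\theta_0)\circ\theta_t^{-1}$ is available on $\theta_t(O)$. The curves $t\mapsto\theta_t(s)$ are trajectories of the time-dependent field $Y_t$. By Euler's method, the composition of the time-$1/k$ maps of $Y_0,Y_{1/k},\dots,Y_{(k-1)/k}$ converges to $\theta_1\circ\theta_0^{-1}$ near $\theta_0(\An)$. Hence finitely many moves bring $\theta_0$ arbitrarily close to $\theta_1$ on $\An$.

Every intermediate map $\theta$ is real, injective near $\An$, and maps $\TT$ onto $\TT$. So the passage from $\cos\theta$ to $\sin\theta$, or back, is a fold step. Each move acts on one of these two functions by a member of $\cS_1$. This gives the required sequence.
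\end{proof}

\section{Connecting lemmas}\label{sec:connect}

From now until Section~\ref{sec:example}, we fix an analytic $f_0\in\cW$. The union of $K_0$, the orbit of $p$, and the circles $f_0^j(\Gamma)$ with $j\ne0$ is compact and disjoint from $\Gamma$. Choose a real polynomial $q$ on $\CC^N$ such that $q>2$ on this union and $q<1$ on $\Gamma$. For small $\delta$, put
\[
V=\{\zeta\in M_\delta\mid\re q(\zeta)>2\}.
\]
We write $\|u\|_V$ for the norm in the space $H^\infty(V)^N$ of bounded holomorphic maps $V\to\CC^N$. Let $\cU$ be a small neighborhood of $f_0$ in $\Diff_\delta(M)$. The sizes of $\delta$ and $\cU$ will be fixed in Lemma~\ref{lem:annulus}. We keep the notation $P,Q,\Lambda,p$ for the continuations to $f\in\cU$. The orbit of $p$ stays in $V$.

\subsection{Creation of a cycle}

Write $\omega_1=\arg\lambda/2\pi$, $\omega_2=\arg\mu/2\pi$ and $\beta=-\log|\lambda|/\log|\mu|$.

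\begin{lemma}\label{lem:cycle}
The maps $f\in\cU\cap\cO_\delta$ with the following properties are dense in $\cU$.
\begin{itemize}
\item[(C1)] The numbers $1,\beta,\omega_1,\beta\omega_2$ are rationally independent. At each of $P$ and $Q$, the multipliers $\kappa_1,\dots,\kappa_d$ satisfy Siegel's condition: for some $C>0$, we have $|\kappa^k-\kappa_i|\ge C^{-1}|k|^{-C}$ for all $i$ and all multi-indices with $|k|\ge2$.
\item[(C2)] There is a point $r\in W^u(Q)\cap W^s(P)$ whose orbit lies in $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $f\in\cU\cap\cO_\delta$. Small polynomial perturbations vanishing at $P$ and $Q$ move the multipliers over an open set. Almost every choice satisfies (C1), since $\log|\kappa^k/\kappa_i|$ is a non-trivial integer combination of the logarithms of $d-1$ independent moduli. So we may assume (C1).

By the blender condition, there are $\omega\in\Lambda$ and $r\in W^u(\omega)\cap W^s(P)$ with orbit in $\Int K_0$. The point $r$ is isolated in the compact set formed by $\Lambda$, $P$ and this orbit. As in \cite{BT}, we approximate bump functions by polynomials. This gives real polynomial maps $u^1,\dots,u^d$ with zero $1$-jets at $P$ and $Q$, whose values at $r$ form a fixed basis of $T_{f(r)}M$, and which are $\eps$-small in $C^1$ on a fixed neighborhood of the rest of that compact set. Put $f_t=f\oplus\sum t_iu^i$.

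Fix transversals to $W^u(\omega)$ at $r$ and to $W^s(P)$ at $f(r)$. For $\omega'\in\Lambda$ near $\omega$, let $r^-(\omega',t)$ and $r^+(t)$ be the points where the continuations of the corresponding pieces of $W^u(\omega')$ and $W^s(P)$ meet these transversals. They are continuous in $(\omega',t)$. They are obtained by the contraction principle (see \cite{Sh}) from the values of $f_t$ near the rest of the compact set. Hence
\[
|r^-(\omega,t)-r|+|r^+(t)-f(r)|\le C\eps|t|,
\]
with $C$ independent of $\eps$. In a suitable chart at $f(r)$, we get
\[
f_t(r^-(\omega,t))-r^+(t)=t+O(\eps|t|)+o(|t|).
\]
For small $\eps$, this map has degree one on every small sphere about $t=0$. The set $W^u(Q)\cap\Lambda$ is dense in $\Lambda$, so we can replace $\omega$ by a nearby $\omega'\in W^u(Q)$ without changing the degree. A zero of the new map gives (C2) with arbitrarily small $t$. The multipliers have not changed.
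\end{proof}

\subsection{Perturbations which preserve the cycle}

Let $f$ be as in Lemma~\ref{lem:cycle}. Let $\cG$ be the set of holomorphic maps $g:V\to M^\CC$ which are uniformly close to $f$ and have the same $1$-jets at $P$ and $Q$. Choose $\rho>0$ so small that each of $p$ and $r$ is at distance more than $4\rho$ from all other points of the closure of their two orbits. We also require that the closed $\rho$-balls about the points of this closure meet $M^\CC$ inside $V$.

Siegel's theorem (see \cite{Po}) says that a holomorphic germ whose diagonalizable linear part satisfies Siegel's condition has a unique linearization tangent to the identity. The radius of convergence and a bound for the linearization depend only on the linear part and on a bound for the germ in a given ball. Its Taylor coefficients are polynomials in those of the germ. So we obtain charts $\vphi_{P,g}$ and $\vphi_{Q,g}$, with images in the $\rho$-balls, in which $g\in\cG$ takes the forms
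\[
(x',w)\mapsto(K_Px',\mu w),\qquad(x,z,y)\mapsto(K_Qx,\lambda z,\gamma y).
\]
Here $w,z\in\CC^2$, the matrices $K_P,K_Q$ are diagonal, $\|K_P\|<1$ and $\|K_Q\|<|\lambda|$. The charts depend holomorphically on the restriction of $g$ to the $\rho$-balls, and they are real when $g$ is real. After a scaling, the domain of each chart is the product of the unit balls of its blocks of coordinates. By \eqref{eq:psi}, $\psi^s$ is a linear isomorphism applied to $z$ on $\{y=0\}$, and $\psi^u$ is a linear isomorphism applied to $w$ on $\{x'=0\}$.

Fix a large integer $a$ and consider the transition maps
\[
F_g=\vphi_{Q,g}^{-1}\circ g^{2a}\circ\vphi_{P,g},\qquad
G_g=\vphi_{P,g}^{-1}\circ g^{2a}\circ\vphi_{Q,g}.
\]
They are defined on small closed polydiscs centered at the points which represent $f^{-a}(p)$ and $f^{-a}(r)$ in the charts of $f$. We take the polydiscs so small that their iterates up to time $2a$ stay in the $\rho$-balls about the corresponding orbit points. We also require that the $a$-th iterates lie in smaller closed balls $B_p$ and $B_r$, centered at $p$ and $r$, near which $f^{\pm a}\circ\pi$ are holomorphic with values in the charts.

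\begin{lemma}\label{lem:indep}
Let $\dot F$ and $\dot G$ be real polynomial maps of $\CC^d$. There are real polynomial maps $u_k$, with zero $1$-jets at $P$ and $Q$, such that
\[
\frac{d}{dt}\Big|_{t=0}(F_{f\oplus tu_k},G_{f\oplus tu_k})\longrightarrow(\dot F,\dot G)
\]
uniformly on the polydiscs.
\end{lemma}

\begin{proof}
By linearity and symmetry we may assume $\dot G=0$. The derivative is continuous for the supremum norm of $u$ on $B_p\cup K$, where $K$ is a finite union of $\rho$-balls whose centers are real and at distance more than $4\rho$ from $p$. Transporting $\dot F$ along the orbit, we get a real holomorphic map $u_0$ near $B_p$ which, extended by zero near $K$, produces exactly $(\dot F,0)$. It remains to approximate this extension by polynomials.

On $B_p$ we approximate $u_0$ by a Taylor polynomial. The function $h(\zeta)=\sum(\zeta_i-p_i)^2$ satisfies $\re h\le\rho^2$ on $B_p$ and $\re h\ge8\rho^2$ on $K$. By Runge's theorem, there are real polynomials in $h$ which tend to $1$ on $B_p$ and to $0$ on $K$. We multiply the Taylor polynomial by them. Finally, we cancel the small $1$-jets at $P$ and $Q$ by a polynomial of bounded degree.
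\end{proof}

The map $G_f$ sends the center $(0,0,y_*)$ of its polydisc to a point $(x'_*,0)$. By Lemma~\ref{lem:indep}, its $1$-jet there can be moved freely by small polynomial perturbations. So we can keep (C1) and (C2) and arrange the following.
\begin{itemize}
\item[(C3)] At $(0,0,y_*)$, the $w$-component of $G_f$ satisfies $\partial w/\partial y\ne0$, and $\partial w/\partial(z,y)$ has rank two.
\end{itemize}
We then say that $f$ has a {\it regular cycle}. Such maps are dense in $\cU$.

Let $f$ have a regular cycle, and let $u\in H^\infty(V)^N$ be small. We first cancel the $1$-jets of $u$ at $P$ and $Q$ by polynomial interpolation. We then restore the $1$-jet of $G$ by Lemma~\ref{lem:indep} and the implicit function theorem. This gives a real holomorphic map $u\mapsto R(u)$ to a finite-dimensional space of polynomial maps, with $R(0)=0$, such that
\begin{equation}\label{eq:slice}
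g(u)=f\oplus(u+R(u))
\end{equation}
belongs to $\cG$, and $G_{g(u)}$ has the same $1$-jet at $(0,0,y_*)$ as $G_f$. If $u_k$ is given by Lemma~\ref{lem:indep} with $\dot G=0$, then $DR(0)u_k\to0$. Hence the derivative of $u\mapsto F_{g(u)}$ at $0$ in the direction $u_k$ still converges to $\dot F$.

Notice that everything in this subsection applies, with the same charts and polydiscs, when $f$ is replaced by a nearby real map of the form \eqref{eq:slice}.

\subsection{Passage from $Q$ to $P$}

\begin{lemma}\label{lem:link}
Let $f$ have a regular cycle, and let $\ell,\ell'$ be any non-zero real linear forms on $\RR^2$. There are integers $\nu_i\to\infty$ and real holomorphic maps $\Delta_i(u;x,z,w)$, tending to zero uniformly, with the following property. Suppose that $u$ is small, $g=g(u)$, and points $(x,z,y)$ and $(x',w)$ in the domains of the charts satisfy
\begin{equation}\label{eq:link}
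\big(y,\ x',\ \ell(z)-\ell'(w)\big)=\Delta_i(u;x,z,w).
\end{equation}
Then $g^{\nu_i}$ sends $\vphi_{Q,g}(x,z,y)$ to $\vphi_{P,g}(x',w)$, and this piece of orbit lies in $V$.
\end{lemma}

\begin{proof}
By (C3), there are linear coordinates $(L_1,L_2)$ on the $w$-plane such that, at $(0,0,y_*)$, the $y$-derivatives of $L_1(w)$ and $L_2(w)$ are $0$ and $1$. We solve for $y$ in terms of $v=L_2(w)$ and write $G_g$ as
\[
y=\mathsf Y_g(x,z,v),\qquad x'=\mathsf X_g(x,z,v),\qquad L_1(w)=\mathsf E_g(x,z,v).
\]
Uniformly in $g$, we have $\mathsf E_g=L(z)+O(|x|+|z|^2+|v|^2)$. The form $L$ is non-zero by (C3), and it does not depend on $g$.

Put $\sigma=(K_Q^mx,\lambda^mz,L_2(\mu^{-k}w))$. The iterate $g^{m+2a+k}$ joins the two points, along an orbit in $V$, provided that
\begin{equation}\label{eq:cross}
y=\gamma^{-m}\mathsf Y_g(\sigma),\qquad x'=K_P^k\mathsf X_g(\sigma),\qquad L_1(\mu^{-k}w)=\mathsf E_g(\sigma).
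\end{equation}
By (C1) and Kronecker's theorem, the triples $(m\omega_1,k\omega_2,k-m\beta)$ with large $m$ and $k$ are dense in $(\RR/\ZZ)^2\times\RR$. Hence there are $m,k\to\infty$ and a constant $C>0$ such that, with $t=C|\lambda|^{-m}$,
\[
t\,L\circ\lambda^m\to\ell,\qquad t\,L_1\circ\mu^{-k}\to\ell'.
\]
Multiply the last equation of \eqref{eq:cross} by $t$. Since $|\mu|^{-k}$ is comparable with $|\lambda|^m$, the remainder is $O(|\lambda|^{-m}\|K_Q\|^m+|\lambda|^m)$. So \eqref{eq:cross} takes the form \eqref{eq:link}.
\end{proof}

\section{Closing of heteroclinic annuli}\label{sec:closing}

Let $f\in\cU$ be holomorphic on $M_{\delta'}$ for some $\delta'>\delta$. A {\it heteroclinic annulus} of $f$ is a pair $(\An,c)$, where $c$ is a real holomorphic embedding of a neighborhood of an annulus $\An$ into $M_{\delta'}$, such that:
\begin{enumerate}
\item $\re q\circ c<1$ on $\An$, and $|\im c|>\delta$ on $\partial\An$;
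\item there are real holomorphic maps $c_j$, $j\in\ZZ$, with $c_0=c$ and $f\circ c_j=c_{j+1}$. The sets $c_j(\An)$ with $j\ne0$ lie in a compact subset of $V$. They converge to $P$ as $j\to-\infty$ and to $Q$ as $j\to+\infty$.
\end{enumerate}
The central linearizations are holomorphic on the complex local invariant manifolds, so $\psi^s\circ c$ and $\psi^u\circ c$ extend holomorphically from $\TT$ to a neighborhood of $\An$.

\begin{lemma}\label{lem:annulus}
If $\delta$, and then $\cU$, are small enough, every $f\in\cU\cap\cO_\delta$ has heteroclinic annuli $(\An,c)$ and $(\An',c)$ such that
\[
\An'\subset\Int\An,\qquad\max_{\An'}|\im c|<\min_{\partial\An}|\im c|.
\]
Moreover, each of the functions $\ell\circ\psi^s\circ c$ and $\ell'\circ\psi^u\circ c$ has the form $A\cos\theta+B$, where $A\ne0$ and $B$ are real and $\theta$ is monotone near $\An$.
\end{lemma}

\begin{proof}
We begin with $f_0$. Let $c^0:\TT\to\Gamma$ have constant speed $v$, and put $c^0_j=f_0^j\circ c^0$. These maps are holomorphic and uniformly bounded on one strip about $\TT$, since for large $|j|$ they lie in the complex local invariant manifolds. On $\Sigma=\{|\im s|\le2\delta/v\}$, the condition on $Df_0^j$ gives
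\[
|c_j^0(s)-c_j^0(\re s)|\le\delta/2+O(\delta^2)\qquad(j\ne0).
\]
An analytic function on $\TT$ with exactly two critical points, both non-degenerate, equals $A\cos\theta^0+B$ for an increasing analytic circle diffeomorphism $\theta^0$. So we can take $\delta$ so small that:
\begin{itemize}
\item the sets $c_j^0(\Sigma)$, $j\ne0$, lie in a compact subset of $V$, and $\re q\circ c^0<1$ on $\Sigma$;
\item $c^0$ embeds $\Sigma$ as a curve of transverse intersection of the complex invariant manifolds, and $|(c^0)'(s)-(c^0)'(\re s)|<v/10$;
\item the two functions $\theta^0$ satisfy $\re(\theta^0)'>0$ on $\Sigma$.
\end{itemize}

Now let $\|f-f_0\|_\delta<\eps$. The piece of the complex $W^u(P)$ near $c^0(\Sigma)$ and the piece of the complex $W^s(Q)$ near $c^0_1(\Sigma)$ depend only on the values of $f$ on a compact subset of $V$. The same is true of the central linearizations on them. Thus the first piece has a holomorphic parametrization $\Phi_f(s,\tau)$ on a fixed neighborhood of $\Sigma\times\{0\}$, with $\Phi_{f_0}(s,0)=c^0(s)$. The second has a holomorphic equation $\Psi_f=0$. All these objects vary continuously with $f$.

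Choose $\delta'\in(\delta,3\delta/2)$ such that $f$ is holomorphic on $M_{\delta'}$ and $\|f-f_0\|_{\delta'}<\eps$. Extend $f-f_0$ from $M_{\delta'}$ to a Lipschitz map $e$ on $\CC^N$ which commutes with conjugation and has supremum norm and Lipschitz constant $O(\eps)$. Put $\tilde f=f_0\oplus e$. By transversality and the contraction principle, the equation
\[
\Psi_f(\tilde f(\Phi_f(s,\tau)))=0
\]
has a unique small solution $\tau(s)$ on $\Sigma$. Put $c(s)=\Phi_f(s,\tau(s))$. As $\eps\to0$, the maps $c$, $\psi^u\circ c$ and $\lambda^{-1}\psi^s\circ\tilde f\circ c$ converge to those of $f_0$ in the Lipschitz norm on $\Sigma$. They are holomorphic wherever $c(s)\in M_{\delta'}$.

For small $\eps$, the map $c$ is an embedding. On each vertical half-segment of $\Sigma$, the function $|\im c|$ increases strictly from $0$ to a value greater than $3\delta/2$. So $\{|\im c|\le t\}$ is an annulus for each $t\in(\delta,\delta')$, and it gives a heteroclinic annulus. We take two of these as $\An'$ and $\An$.

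Finally, normalize the two real critical values of $\ell\circ\psi^s\circ c$ to $\pm1$. The normalized function equals $\cos\theta$, where $\theta$ is Lipschitz-close to $\theta^0$ on $\Sigma$. Near the two critical points this follows from the holomorphic Morse lemma, and elsewhere from the local invertibility of the cosine. The lift of $\Sigma$ is convex, so $\theta$ is monotone. The function $\ell'\circ\psi^u\circ c$ is treated in the same way.
\end{proof}

Let $(\An,c)$ be any heteroclinic annulus, and take $\delta<\delta_1<\delta_2<\min_{\partial\An}|\im c|$. For large $T$, the convex domains
\[
\Omega_i=\{\zeta\in\CC^N\mid|\im\zeta|<\delta_i,\ |\re\zeta|<T+i\}\qquad(i=1,2)
\]
satisfy $M_{\delta_1}\subset\Omega_1\Subset\Omega_2$ and $c(\partial\An)\cap\overline{\Omega_2}=\emptyset$.

\begin{lemma}\label{lem:extension}
There is $B>0$ with the following property. For every $\tilde c\in\cH^N$ close enough to $c$ and every $h\in\cH$, there is a real holomorphic function $H$ on $\Omega_1$ such that $H\circ\tilde c=h$ on $\TT$ and $\sup|H|\le B\|h\|$.
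\end{lemma}

\begin{proof}
By the holomorphic tubular neighborhood theorem (see \cite{Fo}), there are an open set $O\supset c(\Int\An)$ in $\CC^N$ and a holomorphic map $S:O\to\Int\An$ with $S\circ c=\mathrm{id}$. The set $K=c(\An)\cap\overline{\Omega_2}$ is compact in $O$. Take a smooth function $\chi\ge0$ with compact support in $O$, equal to $1$ near $K$.

If $\tilde c$ is close to $c$, then $S\circ\tilde c$ has a holomorphic inverse close to the identity near $S(\supp\chi)$. Put
\[
\tilde S=(S\circ\tilde c)^{-1}\circ S,\qquad\sigma(\zeta)=\zeta-\tilde c(\tilde S(\zeta)).
\]
In $O\cap\overline{\Omega_2}$, the map $\zeta-c(S(\zeta))$ vanishes only on $K$. So $|\sigma|$ is bounded below on $\overline{\Omega_2}\cap\supp d\chi$, uniformly in $\tilde c$. Therefore, for a large $C$ independent of $\tilde c$, the function
\[
\phi=(N-1)\chi\log|\sigma|^2+C|\zeta|^2
\]
is plurisubharmonic in $\Omega_2$. It is uniformly bounded above, and uniformly bounded on $\Omega_2\cap\supp d\chi$.

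The form $\eta=(h\circ\tilde S)\bar\partial\chi$ is $\bar\partial$-closed. Since $\Omega_2$ is pseudoconvex, H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives a solution of $\bar\partial v=\eta$ with
\[
\int_{\Omega_2}|v|^2e^{-\phi}(1+|\zeta|^2)^{-2}\le\int_{\Omega_2}|\eta|^2e^{-\phi}\le C'\|h\|^2 .
\]
Near a point of $\tilde c(\TT)$, the function $v$ is holomorphic. The weight $e^{-\phi}$ is not integrable there, because $\sigma$ vanishes on a complex curve. Hence $v=0$ on $\tilde c(\TT)$. The function $H=\chi\cdot(h\circ\tilde S)-v$ is holomorphic in $\Omega_2$, has the required values, and has $L^2$-norm $O(\|h\|)$. This bounds it on $\Omega_1$. To make it real, we replace it by $(H(\zeta)+\overline{H(\bar\zeta)})/2$.
\end{proof}

In the next lemma, $c'_u$ and $c_u$ stand for the beginning and the end of a long piece of orbit. The point is that $C$ does not depend on $\eps$.

\begin{lemma}\label{lem:closing}
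Suppose that there are $C>0$, a ball $\mathcal B$ about $0$ in the real part of $H^\infty(V)^N$, and a finite-dimensional normed space $\mathcal R$ of real polynomial maps with the following property. For every small $\eps>0$ there is a continuous map
\[
\mathcal B\ni u\mapsto(v_u,c_u,c'_u)\in\mathcal R\times\cH^N\times\cH^N
\]
such that $c_u$ and $c'_u$ take values in $M^\CC$ and
\begin{equation}\label{eq:hyp}
\|v_u\|+\|c_u-c\|+\|c'_u-f\circ c\|\le C\|u\|_V+\eps .
\end{equation}
Then there are an arbitrarily small $\eps$ and an arbitrarily small real holomorphic map $u$ on $\Omega_1$ such that $g=f\oplus(u+v_u)$ satisfies $g\circ c_u=c'_u$ on $\TT$. In particular, $g$ is holomorphic on $M_{\delta_1}$ and arbitrarily close to $f$ in $\Diff_\delta(M)$.
\end{lemma}

\begin{proof}
We will choose a large $t$, then an arbitrarily small $\eps_1$, and put $\eps=e^{-2t}\eps_1$. Let $\mathcal K$ be the set of real holomorphic maps $H:\Omega_1\to\CC^N$ with $|H|\le\eps_1$. It is convex, and compact for locally uniform convergence. For $H\in\mathcal K$, put $u=e^{-tq}H$ and
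\[
h_H=e^{t\,q\circ c_u}\big(c'_u-f\circ c_u-v_u\circ c_u\big)\in\cH^N .
\]
Since $\re q>2$ on $V$, we have $\|u\|_V\le e^{-2t}\eps_1$. Since $\re q<1$ near $c(\An)$, inequality \eqref{eq:hyp} gives $\|h_H\|\le C_1e^{-t}\eps_1$, with $C_1$ independent of $t$ and $\eps_1$. Fix $t$ such that $NBC_1e^{-t}\le1$. By Lemma~\ref{lem:extension}, the convex set
\[
\mathcal T(H)=\{H'\in\mathcal K\mid H'\circ c_u=h_H\text{ on }\TT\}
\]
is non-empty. As $V\Subset\Omega_1$, the maps $c_u$ and $h_H$ depend continuously on $H$, so $\mathcal T$ has closed graph.

The Kakutani--Fan theorem \cite{Fa} says that a correspondence with closed graph and non-empty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. If $H\in\mathcal T(H)$, then $(f+u+v_u)\circ c_u=c'_u$ on $\TT$. Applying $\pi$, we get $g\circ c_u=c'_u$. The last assertion follows from Cauchy's estimates.
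\end{proof}

\section{Creation of circles of periodic points}\label{sec:creation}

We first reduce Theorem~\ref{thm:growth} to Theorem~\ref{thm:circles} by Kaloshin's argument \cite{Ka}.

\begin{proof}[Proof of Theorem~\ref{thm:growth} from Theorem~\ref{thm:circles}]
Let $\cU_k$ be the set of $f\in\cU$ such that $\#\Per_h(f,n)\ge na_n$ for some $n\ge k$. It is open, and every map in $\bigcap_k\cU_k$ satisfies \eqref{eq:fast}. So it suffices to show that $\cU_k$ is dense.

Let $f$ have a circle of points of least period $n\ge k$. Choose $a_n$ distinct orbits which meet this circle. Take a real polynomial map $u$ vanishing on these orbits, whose derivative along $M$ equals $Df$ at one point of each orbit and is zero at the other points. The orbits remain periodic for $f\oplus tu$, and their multipliers are multiplied by $1+t$. For all small $t\ne0$ they are hyperbolic, so $f\oplus tu\in\cU_k$.
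\end{proof}

Let $f$ have a regular cycle and a heteroclinic annulus $(\An,c)$. For a large fixed integer $b$, we can write
\[
c_{-b}=\vphi_{P,f}(0,W),\qquad c_{b+1}=\vphi_{Q,f}(X,Z,0).
\]
The maps $W$ and $Z$ differ from $\psi^u\circ c$ and $\psi^s\circ c$ by linear isomorphisms.

We also put $F_g:(x',w)\mapsto(x,z,y)$ in cross form. Transversality at $p$ means that $\partial y/\partial w\ne0$. Choose a real affine function $\tau$ of $w$, vanishing at the center of the polydisc, such that $(x',\tau,y)$ are local coordinates on the graph of $F_g$. Then $w$, $x$ and $z$ are holomorphic functions of $(x',\tau,y)$ and of $g$. The heteroclinic arc is given by $x'=0$, $y=0$. We denote its two projections by $w_g(\tau)$ and $z_g(\tau)$. They are defined on a fixed disc $D$ about $0$, and $\alpha(w_g)\alpha(z_g)<0$ for real $g$ close to $f$.

A {\it chain} for $(f,\An,c)$ consists of functions $\tau_1,\dots,\tau_n\in\cH$ with values in $D$ and non-zero real linear forms $\ell_j,\ell'_j$, $0\le j\le n$, which satisfy two conditions.
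\begin{enumerate}
\item With $Z_0=Z$, $W_{n+1}=W$, and $(W_j,Z_j)=(w_f,z_f)\circ\tau_j$ for $1\le j\le n$, we have
\begin{equation}\label{eq:chain}
\ell_j\circ Z_j=\ell'_j\circ W_{j+1}\qquad(0\le j\le n).
\end{equation}
\item For $0\le j<n$, put $D_j=\ell'_j\circ w_f'\circ\tau_{j+1}$. Either $D_j$ has no zero in $\An$, or $j\ge2$ and $D_j$ has exactly two zeros $s_j^\pm$. In the latter case they are real and simple, and
\begin{equation}\label{eq:scales}
\tau_j(s_j^+)\ne\tau_j(s_j^-),\qquad|\tau_j(s_j^\pm)|>\max_{i<j}\|\tau_i\|.
\end{equation}
\end{enumerate}
By Lemma~\ref{lem:link}, a chain can be viewed as a circle of periodic orbits which spend infinite time near $P$ and $Q$. Theorem~\ref{thm:circles} follows from the density of regular cycles and the next two lemmas.

\begin{lemma}\label{lem:first}
Every $f\in\cU\cap\cO_\delta$ with a regular cycle is a limit of maps in $\cU\cap\cO_\delta$ which have a regular cycle, a heteroclinic annulus and a chain.
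\end{lemma}

\begin{proof}
Take $\An$, $\An'$ and $c$ from Lemma~\ref{lem:annulus}, and choose $\delta_1$ strictly between $\max_{\An'}|\im c|$ and $\min_{\partial\An}|\im c|$. We absorb the linear isomorphisms into $\ell$ and $\ell'$, so that $\ell\circ Z$ and $\ell'\circ W$ have the form $A\cos\theta+B$.

Fix $\eps>0$. By Proposition~\ref{prop:cancel}, there is a sequence of steps $\xi_1,\dots,\xi_n$ with
\[
\xi_1=\ell\circ Z,\qquad\|\xi_n-\ell'\circ W\|<\eps .
\]
By repeating terms, we may assume that every regular or fold step is preceded by an affine step.

We realize these steps on the arc of $g=g(u)$, where $u$ is real and lies in a fixed small ball. Let $e_0,e_1$ be the basis dual to $z_g(0),z_g'(0)$, and let $e'_0,e'_1$ be the basis dual to $w_g(0),w_g'(0)$. Uniformly in $u$,
\[
e_0(z_g(\tau))=1+\tfrac12\alpha(z_g)\tau^2+O(\tau^3),\qquad e_1(z_g(\tau))=\tau+O(\tau^2),
\]
and similar formulas hold for $w_g$. Choose scales $\sigma_j>0$ inductively so that, whenever $\xi_j\mapsto\xi_{j+1}$ is a regular or fold step,
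\[
\sigma_j>2\max_{i<j}\sigma_i(\|\xi_i\|+1),\qquad
\sigma_{j+1}=\sigma_j\sqrt{-\alpha(z_g)/\alpha(w_g)} .
\]
The preceding affine step leaves $\sigma_j$ free, and we take all free scales independent of $u$. We look for $\tau_j$ in the form $\eta\sigma_j\hat\xi_j$, with $\eta>0$ small.

At the two ends, put
\[
\ell_0=\ell,\quad\ell'_0=\frac{e'_1}{\eta\sigma_1},\qquad
\ell_n=\frac{e_1}{\eta\sigma_n},\quad\ell'_n=\ell'.
\]
For an affine step $\xi_{j+1}=A\xi_j+B$, put
\[
\ell_j=\frac{Ae_1}{\eta\sigma_j}+Be_0,\qquad\ell'_j=\frac{e'_1}{\eta\sigma_{j+1}}.
\]
For a regular or fold step, put $\kappa=2/(\alpha(z_g)\eta^2\sigma_j^2)$ and
\[
\ell_j=(\kappa-1+B_j)e_0+\frac{A_je_1}{\eta\sigma_j},\qquad\ell'_j=\kappa e'_0.
\]
Here $A_j=B_j=0$ for a regular step, while for a fold step $A_j$ and $B_j$ are real unknowns. Equations \eqref{eq:chain} with $j<n$, written for the arc of $g$, become
\begin{gather*}
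\hat\xi_1=\xi_1+O(\eta),\qquad\hat\xi_{j+1}=A\hat\xi_j+B+O(\eta),\\
\hat\xi_j^2+\hat\xi_{j+1}^2-1+A_j\hat\xi_j+B_j=O(\eta),
\end{gather*}
respectively. The remainders are $O(\eta)$ together with their derivatives in the unknowns, uniformly in $u$.

For $\eta=0$, we have the solution $\hat\xi_j=\xi_j$, $A_j=B_j=0$. The derivative of the system there is triangular with invertible diagonal. Indeed, at a fold step the diagonal term is
\[
\cH\times\RR^2\ni(h,A_j,B_j)\mapsto2\xi_{j+1}h+A_j\xi_j+B_j\in\cH .
\]
It is an isomorphism because $\xi_j$ takes different values at the two simple zeros of $\xi_{j+1}$. So, for small $\eta$, the system has a solution which is $O(\eta)$-close to this one and continuous in $u$. The function $\eta\sigma_{j+1}D_j$ equals $1+O(\eta)$ for $j=0$ and at affine steps, and $-2\xi_{j+1}+O(\eta)$ at the other steps. Together with the choice of the scales, this gives the second condition in the definition of a chain.

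It remains to satisfy \eqref{eq:chain} for $j=n$. Take $e\in\RR^2$ with $\ell'(e)=1$, and put
\[
W_u=W+(\ell_n\circ z_g\circ\tau_n-\ell'\circ W)\,e .
\]
The last equation holds with $W_u$ in place of $W$, and $\|W_u-W\|\le2\eps|e|$ for small $\eta$. Define
\[
c_u=g^b\circ\vphi_{P,g}(0,W_u),\qquad c'_u=g^{-b}\circ\vphi_{Q,g}(X,Z,0),\qquad v_u=R(u),
\]
where the inverse branches are taken along $c_1,\dots,c_{b+1}$. These formulas use $g$ only on a compact subset of $V$, and $b$ does not depend on $\eps$. Hence \eqref{eq:hyp} holds, after renaming $\eps$.

Lemma~\ref{lem:closing} now gives $g=g(u)$, close to $f$ and holomorphic on $M_{\delta_1}$, with $g\circ c_u=c'_u$ on $\TT$. Since $c_u$ is close to $c$, it maps a neighborhood of $\An'$ into $M_{\delta_1}$, and the identity extends there. Thus $(\An',c_u)$ is a heteroclinic annulus of $g$, with projections $W_u$ and $Z$. The functions $\tau_j$, restricted to $\An'$, form a chain for it. The cycle remains regular by \eqref{eq:slice}.
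\end{proof}

In the preceding proof, we matched the folds by adjusting the linear forms. For true orbits these forms are determined by integer passage times, and cannot be adjusted continuously. However, the number of folds is now fixed, and \eqref{eq:scales} lets us control them by perturbing the map.

\begin{lemma}\label{lem:second}
Suppose that $f\in\cU\cap\cO_\delta$ has a regular cycle, a heteroclinic annulus and a chain. Then, for every $n_0$, the map $f$ is a limit of maps which have an embedded analytic circle of points of the same least period, greater than $n_0$.
\end{lemma}

\begin{proof}
Let $g(u)$ be the family \eqref{eq:slice} through this $f$. Keep the forms $\ell_j,\ell'_j$ and the map $Z$ fixed. Regard the differences of the two sides of \eqref{eq:chain} with $0\le j<n$, written for the arc of $g(u)$, as a map
\[
\mathcal F:(u,\tau_1,\dots,\tau_n)\mapsto(\mathcal F_0,\dots,\mathcal F_{n-1})\in\cH^n .
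\]
Its derivative in $(\tau_j)$ at the given chain is triangular, and the diagonal terms are the multiplications by $-D_j$. So this derivative is injective and has closed range of finite codimension.

We claim that the derivatives in the directions of real polynomial maps $u$ span a complement to this range. Otherwise there is a non-zero continuous functional $(L_0,\dots,L_{n-1})$ on $\cH^n$ which annihilates all these derivatives and the range. Let $j$ be the largest index with $L_j\ne0$. Varying $\tau_{j+1}$, we see that $L_j$ vanishes on $D_j\cH$. Hence $D_j$ has two zeros, and
\[
L_j(h)=k_+h(s_j^+)+k_-h(s_j^-).
\]
For a real polynomial curve $\dot z(\tau)$, apply Lemma~\ref{lem:indep} with $\dot F=(0,\dot z\circ\tau,0)$ and $\dot G=0$. In the limit, $w_g$ does not vary and $z_g$ varies by $\dot z$. Therefore
\[
\sum_{i=1}^jL_i(\ell_i\circ\dot z\circ\tau_i)=0 .
\]
Write $\tau^\pm=\tau_j(s_j^\pm)$, take $e\in\RR^2$ with $\ell_j(e)=1$, and substitute
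\[
\dot z(\tau)=\Big(\frac{\tau}{\tau^+}\Big)^k\frac{\tau-\tau^-}{\tau^+-\tau^-}\,e .
\]
By \eqref{eq:scales}, the terms with $i<j$ tend to zero as $k\to\infty$. The last term equals $k_+$, so $k_+=0$. Similarly $k_-=0$. This contradiction proves the claim.

Thus there is a finite-dimensional space $\mathcal E$ of real polynomial maps such that the derivative of $\mathcal F$ is an isomorphism from $\mathcal E\times\cH^n$ to $\cH^n$.

We now write the equations for true orbits. The parameter is a small real $u\in H^\infty(V)^N$. The unknowns are $t\in\mathcal E$ and functions
\[
\tau_1,\dots,\tau_n,\ \omega,\ y_0,\dots,y_n\in\cH,\qquad x'_1,\dots,x'_{n+1}\in\cH^{d-2}.
\]
Put $g=g(u+t)$. For $1\le j\le n$, the coordinates $(x'_j,\tau_j,y_j)$ determine a point $(x'_j,W_j)$ and its image $(X_j,Z_j,y_j)$ under $F_g$. At the ends, put $(X_0,Z_0)=(X,Z)$ and $W_{n+1}=W+\omega e$, where now $\ell'_n(e)=1$. For each $0\le j\le n$, we impose equation \eqref{eq:link}, with the forms $\ell_j,\ell'_j$, on the points
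\[
(X_j,Z_j,y_j)\quad\text{and}\quad(x'_{j+1},W_{j+1}).
\]
As $i\to\infty$, this system converges to
\[
y_j=0,\qquad x'_{j+1}=0,\qquad\ell_j\circ Z_j=\ell'_j\circ W_{j+1}\qquad(0\le j\le n).
\]
By Cauchy's estimates, the convergence is $C^1$ in the unknowns and uniform in $u$. For $u=0$, the chain gives a solution of the limit system with $t=0$ and $\omega=0$. The derivative in the unknowns is invertible there. Indeed, the first two groups of equations determine $y_j$ and $x'_j$, the third group with $j<n$ determines $(t,\tau_1,\dots,\tau_n)$, and the last equation determines $\omega$.

By the implicit function theorem, for all $u$ in a fixed ball and all large $i$, the system has a solution. It is continuous in $u$ and lies within $C\|u\|_V+o(1)$ of the one given by the chain, where $C$ does not depend on $i$. Define
\begin{gather*}
c_u=g^b\circ\vphi_{P,g}(x'_{n+1},W_{n+1}),\qquad c'_u=g^{-b}\circ\vphi_{Q,g}(X,Z,y_0),\\
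v_u=t+R(u+t).
\end{gather*}
For any given $\eps$, these satisfy \eqref{eq:hyp} when $i$ is large. By Lemma~\ref{lem:link}, we have
\[
c_u=g^{\nu-1}\circ c'_u
\]
for an integer $\nu$, which we can take greater than $n_0$. All points of this piece of orbit except the last lie in $V$.

Lemma~\ref{lem:closing} gives $u$ such that $g$ is close to $f$ and $g\circ c_u=c'_u$ on $\TT$. Then $g^\nu$ fixes every point of $c_u(\TT)$. This is an embedded analytic circle, since $c_u$ is close to $c$ on $\An$. During one period, each orbit visits $\{q<1\}$ exactly once. Hence $\nu$ is the least period.
\end{proof}

This completes the proof of Theorems~\ref{thm:circles} and~\ref{thm:growth}.

\section{Robustness of the conditions and an example}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
We first prove that $\cW$ is open. On $W^s_{\rm loc}(Q)$, the $C^2$-norm of $f^n$ in a chart centered at $Q$ is $O((|\lambda|+\eps)^n)$. The difference of two consecutive terms of \eqref{eq:psi} equals $\lambda^{-n-1}\Pi\circ(f-Df_Q)\circ f^n$. Its $C^2$-norm is therefore $O(|\lambda|^{-n}(|\lambda|+\eps)^{2n})$, locally uniformly in $f$. So $\psi^s$ is $C^2$ and depends continuously on $f$ in the $C^2$-topology, and the same holds for $\psi^u$.

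Transverse intersections persist and move continuously in $C^2$. Hence the sign condition and the condition on critical points are open. The conditions on $f^j|_\Gamma$ persist by continuity for bounded $|j|$, and by uniform contraction on the local invariant manifolds for large $|j|$. The remaining conditions are open by their form.

Now we construct an example $f$ in $\RR^d$, with coordinates $(x,z,y)\in\RR^{d-3}\times\RR^2\times\RR$. Let $I$ be the rotation of $\RR^2$ by $\pi/2$. Let $K_Q$ and $K_P$ be diagonal matrices with distinct entries in $(0,1/10)$. On the three slabs
\[
S_j=[-1,1]^{d-1}\times\{|y-j/2|\le1/5\}\qquad(j=-1,0,1),
\]
put $f(x,z,y)=(K_Qx,h_j(z),10y-5j)$, where
\[
h_0(z)=\tfrac1{10}Iz,\qquad h_{\pm1}(z_1,z_2)=\big(\tfrac34z_1\pm\tfrac15,\ \tfrac1{10}z_2\pm\tfrac12\big).
\]
The three images are disjoint. The maximal invariant set $\Lambda$ in the slabs is a horseshoe containing $Q=0$.

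This horseshoe is a blender in the sense of \cite{BD}. Indeed, consider the graphs of maps $(x,z_2)\mapsto(z_1,y)$ over $[-1,1]^{d-2}$, with $|z_1|\le1/2$ and $|y|\le1$. We bound their Lipschitz constant by a fixed number so small that $z_1$ oscillates by less than $1/20$. On such a graph, either $z_1\ge-1/20$ everywhere or $z_1\le1/20$ everywhere. Its preimage in $S_1$ in the first case, or in $S_{-1}$ in the second, is again such a graph. The preimage has $|z_1|\le2/5$, $|y|\le3/5$ and a Lipschitz constant at most $2/15$ times the original one. So this property persists under $C^1$-small perturbations. It follows that, robustly, each such graph contains a point whose backward orbit stays in the slabs. This point belongs to $W^u(\Lambda)$.

On a distant cube $S'$ with center $P$ and coordinates $(x',w)$, put $f(x',w)=(K_Px',10Iw)$. We prescribe $f$ on three more sets.
\begin{enumerate}
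\item Let $D_0=[-1,1]^d\cap\{z_1=0,\ y=9/10\}$. A thin neighborhood of $D_0$ is mapped affinely into $\Int S'\setminus f(S')$, with $D_0$ going into $\{x'=0\}$.
\item A small ball about a point $(0,w_*)\in f(S')\setminus S'$ is embedded in $S_0\setminus\bigcup_jf(S_j)$ so that, for a small $\eps>0$,
\[
(0,w_*+v)\mapsto\big(0,\ z_*+v/10,\ |v|^2-\eps^2\big).
\]
\item A small ball about another such point $p=(0,w_\#)$ is embedded in the same set, near a different point, so that
\[
(0,w_\#+v)\mapsto\big(0,\ z_\#+Av,\ |w_\#+v|^2-|w_\#|^2\big).
\]
Here $A$ is an invertible matrix with $Aw_\#=-z_\#$.
\end{enumerate}
All these maps can be taken to be orientation-preserving embeddings of disjoint balls with disjoint images. By the disc theorem \cite{Pa}, they extend to a compactly supported diffeomorphism of $\RR^d$.

By the first item, $W^s(P)$ robustly contains one of the graphs considered above. So the blender condition holds, with $K_0$ a small neighborhood of $S_{-1}\cup S_0\cup S_1\cup D_0\cup S'$. The second item gives the circle $\Gamma=\{|v|=\eps\}$, which is disjoint from $K_0$ and from its other iterates. Both of its central projections are round circles, and $\|Df^j|_{T\Gamma}\|=10^{-|j|}$. In the third item, the heteroclinic arc is a piece of the circle $|w|=|w_\#|$. In the angular parameter, $w''(0)=-w_\#$ and $z''(0)=z_\#$. Thus $\alpha(w)=-1$ and $\alpha(z)=1$, which is the sign condition.

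Finally, we transfer $f$ to a small ball of $M$ by a chart which distorts ratios of lengths by a factor less than $2$, and extend it by the identity. The resulting map belongs to $\cW$.
\end{proof}

\end{document}
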